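\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Oc}{O_{\mathrm{con}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\title[K\"ahler cone metrics at normal crossings]
{Asymptotic expansions and curvature of K\"ahler cone metrics at normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
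\subjclass[2020]{Primary 32Q20; Secondary 53C55, 35C20}
\keywords{Cone singularities, normal crossing divisors, polyhomogeneous expansions, Bochner normal coordinates, Chern--Weil theory}

\begin{document}

\begin{abstract}
We prove that K\"ahler--Einstein metrics, and more generally constant scalar curvature K\"ahler metrics, with cone angles less than \(2\pi\) along a simple normal crossing divisor have complete asymptotic expansions at every stratum. Using normal coordinates at the crossings we bound the growth of the curvature, and we show that all Chern forms represent the Chern classes of the pair.
\end{abstract}

\maketitle

\section{Introduction}

Tian \cite{Tian} proposed K\"ahler--Einstein metrics with cone angles \(2\pi\beta_i\) along a simple normal crossing divisor \(D=\sum D_i\) as a tool for proving Chern number inequalities. Their existence theory now covers the whole range
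\[
 0<\beta_i<1;
\]
see \cite{GP,Rubinstein}. The regularity problem asks whether these metrics are \emph{polyhomogeneous}, that is, whether they have complete asymptotic expansions at \(D\), including at the points where several components meet.

For smooth \(D\) this was proved by Jeffres--Mazzeo--Rubinstein \cite{JMR}; see also Yin--Zheng \cite{YZ}. Song--Wang \cite{SW} used the expansion to bound the curvature and to prove a Chern--Weil formula for \(c_2\). The extension to normal crossings was announced by Mazzeo--Rubinstein \cite{MR} and deferred to a sequel in \cite{JMR}, but to our knowledge no proof has appeared. What is available at a crossing is the H\"older estimate of Guenancia--P\u aun \cite{GP} and the linear Schauder theory of Guo--Song \cite{GS} and de Borbon--Edwards \cite{dBE}. In this paper we prove polyhomogeneity for all angles and any number of components.

Our approach to the curvature comes from de Borbon \cite{dB}, who treats a smooth divisor. He expands the potential at a single point, removes what can be removed by holomorphic changes of coordinates preserving \(D\), and finds that the first surviving term is a second fundamental form, which produces a simple pole in the curvature. We carry out this normalization at points of every stratum. At a crossing a new term \(2\re(c\,z_1\bar z_2)\) survives. When \(\beta_1,\beta_2>1/2\) it produces the double pole
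\[
 R_{1\bar21\bar2}\sim-\frac{(1-\beta_1)(1-\beta_2)\,c}{z_1\bar z_2},
\]
and it can force logarithms into the expansion.

\subsection*{Outline}
Section~\ref{sec:point} introduces the class of metrics (Definition~\ref{def:metric}), expands their potentials at a point (Proposition~\ref{prop:expansion}), and constructs adapted normal coordinates at a crossing (Proposition~\ref{prop:normal}). Section~\ref{sec:phg} assembles the pointwise expansions and proves polyhomogeneity (Theorem~\ref{thm:main}). Section~\ref{sec:curvature} deduces the growth of the curvature (Theorem~\ref{thm:curvature}), its integrability (Corollary~\ref{cor:Lq}), and the Chern--Weil formula in all degrees (Theorem~\ref{thm:chern}).

\section{Expansion at a point and adapted normal coordinates}\label{sec:point}

\subsection{Cone metrics}
Let \(X\) be a complex manifold of dimension \(n\geq2\). Given \(p\in D\), number the components through \(p\) as \(D_1,\ldots,D_k\). Holomorphic coordinates \((z_1,\ldots,z_k,y^1,\ldots,y^{n-k})\) centred at \(p\) are \emph{adapted} if \(D_i=\{z_i=0\}\). Put
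\[
 r_i=|z_i|^{\beta_i}/\beta_i,\qquad \theta_i=\arg z_i,\qquad
 \rho^2=r_1^2+\dots+r_k^2+|y|^2 .
\]
Then \(\rho^2\) is a potential for the flat metric
\[
 g_\beta=\sum_i|z_i|^{2\beta_i-2}|dz_i|^2+|dy|^2 .
\]
We write \(B_t=\{\rho<t\}\), and \(\delta_\lambda\) for the dilation which multiplies \(r_i\) and \(y\) by \(\lambda\). For a function \(v\), let \(v''\) be the matrix of \(i\partial\bar\partial v\) in the \(g_\beta\)-unitary frame
\[
 |z_i|^{-\beta_i}z_i\partial_{z_i},\qquad \partial_{y^a},
\]
and let \(\Delta v=\tr v''\). In the variables \((r_ie^{i\theta_i},y)\) the metric \(g_\beta\) is uniformly Euclidean. Hence the De Giorgi--Nash--Moser estimates and the usual bound for the Green function apply. Since \(D\) has zero capacity, a bounded function whose Laplacian is bounded off \(D\) solves the same equation weakly across \(D\).

The exponents in our expansions lie in the discrete semigroup
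\begin{equation}\label{eq:Gamma}
 \Gamma=\Bigl\{m_0+\sum_{i=1}^k m_i\bigl(\beta_i^{-1}-1\bigr):m_0,\ldots,m_k\in\mathbb Z_{\geq0}\Bigr\}.
\end{equation}
We always take the H\"older exponent \(\alpha>0\) so small that \(\Gamma\) misses \((0,\alpha]\) and \((2,2+\alpha]\). Let \(C^\alpha\) be the H\"older space of the distance of \(g_\beta\). Following Donaldson \cite{Donaldson}, we write \(v\in C^{2,\alpha}\) if \(v\), the components of \(dv\) in the frame above, and \(v''\) lie in \(C^\alpha\). These spaces do not depend on the adapted coordinates.

We use the following Schauder estimate \cite{GS,dBE}. If \(v\) is a bounded weak solution of \(\Delta v=G\) on an open set \(U\), with \(G\in C^\alpha(U)\), then for \(U'\Subset U\) we have \(v\in C^{2,\alpha}(U')\) and
\begin{equation}\label{eq:schauder}
 \|v\|_{C^{2,\alpha}(U')}\leq C\bigl(\|G\|_{C^\alpha(U)}+\sup_U|v|\bigr).
\end{equation}

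\begin{definition}\label{def:metric}
A \emph{cscK cone metric} is a smooth K\"ahler metric \(g\) on \(X\setminus D\), with constant scalar curvature \(S\), which near each point of \(D\) has a potential \(u\) such that \(u''\) is uniformly positive definite and both \(u\) and \(F=\log\det u''\) lie in \(C^{2,\alpha}\). Thus
\begin{equation}\label{eq:system}
 \log\det u''=F,\qquad \tr\bigl((u'')^{-1}F''\bigr)=-S .
\end{equation}
\end{definition}

\begin{remark}\label{rem:KE}
Let \(X\) be compact, and let \(\omega\) be a K\"ahler--Einstein current with bounded potentials, in a K\"ahler class, for the pair \((X,\sum(1-\beta_i)D_i)\). By \cite[Theorems A and B]{GP}, \(\omega\) is uniformly equivalent to \(g_\beta\) and its potentials are of class \(C^{2,\alpha}\) for some \(\alpha>0\). In view of \eqref{eq:schauder}, it is enough here to know that \(\Delta u\in C^\alpha\). The Einstein equation says that \(F\) is a constant multiple of \(u\) plus a pluriharmonic function. So Definition~\ref{def:metric} includes all these metrics, for every sign of the Einstein constant.
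\end{remark}

\subsection{The model Laplacian}
A \emph{cone polynomial} is a linear combination of functions
\begin{equation}\label{eq:monomial}
 \zeta_1^{m_1}\cdots\zeta_k^{m_k}\,P(r_1^2,\ldots,r_k^2,y,\bar y),
 \qquad \zeta_i\in\{z_i,\bar z_i\},
\end{equation}
where \(P\) is a monomial. Under \(\delta_\lambda\) this is homogeneous of degree \(d+\sum m_i/\beta_i\), where \(d\) is the degree of \(P\) in \(r,y,\bar y\). The degree lies in \(\Gamma\). It lies in \(2+\Gamma\) unless the function is affine in \((z,y)\) and their conjugates. Let \(\cP_s\) be the space of cone polynomials of degree \(s\).

We write \(v\in O_2(N)\), respectively \(v\in O_0(N)\), if \(\lambda^{-N}v\circ\delta_\lambda\) is bounded in \(C^{2,\alpha}\), respectively \(C^\alpha\), on \(\{1/2\leq\rho\leq1\}\) for all small \(\lambda\). A \emph{term of degree \(s\)} is a finite sum \(\rho^s\sum_l(\log\rho)^lw_l\) with dilation invariant \(w_l\). It is of class \(C^{2,\alpha}\) or \(C^\alpha\) if the \(w_l\) are, away from the origin.

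\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(i)] The map \(\Delta:\cP_s\to\cP_{s-2}\) is onto, and the homogeneous harmonic cone polynomials give a complete system of eigenfunctions on the link \(\{\rho=1\}\).
\item[(ii)] Every \(C^\alpha\) term of degree \(s-2>0\) is the Laplacian of a \(C^{2,\alpha}\) term of degree \(s\), with at most one more power of \(\log\rho\).
\item[(iii)] Let \(N>2\), \(N\notin\Gamma\). If \(v\) is bounded near the origin and \(\Delta v\in O_0(N-2)\), then \(v=P+O_2(N)\), where \(P\) is a harmonic cone polynomial of degree less than \(N\).
\end{enumerate}
In \textup{(ii)} and \textup{(iii)} the norms in the conclusion are bounded linearly by those in the hypothesis.
\end{lemma}

\begin{proof}
(i) The Laplacian maps \(\cP_s\) to \(\cP_{s-2}\). If \(P\) is harmonic and homogeneous and \(l\geq1\), then \(\Delta(\rho^{2l}P)\) is a positive multiple of \(\rho^{2l-2}P\). By induction on the degree, \(\Delta:\rho^2\cP_{s-2}\to\cP_{s-2}\) is bijective and \(\cP_s\) is spanned by such products \(\rho^{2l}P\), with \(l\geq0\). Cone polynomials are dense in \(L^2\) of the link, by Fourier series in \(\theta\) and the Weierstrass theorem. This gives completeness.

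(ii) Let \(\Lambda\geq0\) be the Laplacian of the link, which has discrete spectrum, and put \(t=\log\rho\). Then
\[
 4\Delta(\rho^sw)=\rho^{s-2}\bigl((\partial_t+s)(\partial_t+s+2n-2)-\Lambda\bigr)w .
\]
Take \(w\) polynomial in \(t\). On the eigenspace \(\Lambda=s(s+2n-2)\) the operator is \(\partial_t(\partial_t+2s+2n-2)\), which is onto. On the orthogonal complement it is an invertible operator plus a commuting nilpotent one. We obtain a weak solution. It is locally bounded by the De Giorgi--Moser estimate, and so of class \(C^{2,\alpha}\) by \eqref{eq:schauder}.

(iii) The argument is that of Bers \cite{Bers}. Let \(s_-<N<s_+\) be consecutive elements of \(\Gamma\). By (i) and the local sup estimate, a bounded harmonic function on \(B_1\) differs from the part of degree \(<N\) of its expansion by \(O(\rho^{s_+})\).

Cut off \(\Delta v\) so that it is supported in a small ball. Let \(v_j\) be the Newtonian potential of its restriction to \(\{2^{-j-1}<\rho\leq2^{-j}\}\). Then \(|v_j|\leq C2^{-jN}\) everywhere, and \(v_j\) is harmonic on \(B_{2^{-j-1}}\). If \(P_j\) is the part of degree \(<N\) of \(v_j\), scaling gives
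\[
 |v_j-P_j|\leq C2^{-jN}\min\bigl\{(2^j\rho)^{s_+},(2^j\rho)^{s_-}\bigr\}.
\]
Hence \(v_*=\sum_j(v_j-P_j)\) is \(O(\rho^N)\). The function \(v-v_*\) is bounded and harmonic near the origin, so \(v=P+O(\rho^N)\). Applying \eqref{eq:schauder} on rescaled annuli turns this into \(O_2(N)\).
\end{proof}

\subsection{Expansion at a point}
Let \(g\) be a cscK cone metric. Since \(\Delta u-\Delta u(p)\in O_0(\alpha)\), Lemma~\ref{lem:linear}(iii) shows that \(u\) is a cone polynomial of degree at most two, plus \(O_2(2+\alpha)\). The same holds for \(F\). Listing the monomials of degree at most two, we find
\begin{equation}\label{eq:base}
 u=\ell+\sum_is_ir_i^2+H_{a\bar b}\,y^a\bar y^b+O_2(2+\alpha),
\end{equation}
with \(\ell\) pluriharmonic, \(s_i>0\) and \(H>0\). After rescaling each \(z_i\) and making a linear change of \(y\), we have \(s_i=1\) and \(H=I\). We call such coordinates \emph{normalized}. In them \(u''-I\in O_0(\alpha)\) and \(F(p)=0\).

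\begin{proposition}[Expansion at a point]\label{prop:expansion}
In normalized coordinates, for every \(N>2\) with \(N\notin\Gamma\),
\begin{equation}\label{eq:expansion}
 u=\sum_{s\in\Gamma,\ s<N}u_s+O_2(N),\qquad
 F=\sum_{s\in\Gamma,\ s<N}F_s+O_2(N),
\end{equation}
where \(u_s,F_s\) are \(C^{2,\alpha}\) terms of degree \(s\). Those with \(s\leq2\) are cone polynomials, and \(u_s''=F_s''=0\) unless \(s\in2+\Gamma\). The powers of \(\log\rho\) are bounded in terms of \(N\), \(\beta\) and \(\alpha\). All norms are bounded in terms of these data, \(n\), \(|S|\), and the \(C^{2,\alpha}\) norms of \(u\) and \(F\) on a fixed ball.
\end{proposition}

\begin{proof}
We know the statement for \(N=2+\alpha\). Assume it for \(N\), and let \(N<N'\leq N+\alpha\) with \(N'\notin\Gamma\). Say that a function \emph{expands to order \(a\)} if it is a finite sum of \(C^\alpha\) terms with degrees in \(\Gamma\), plus \(O_0(a)\). Since \(N'-2\notin\Gamma\), every term of degree at least \(N'-2\) lies in \(O_0(N'-2)\).

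Put \(A=u''-I\). This matrix lies in \(O_0(\alpha)\) and expands to order \(N-2\). With \(\sigma_j\) the elementary symmetric functions, the first equation in \eqref{eq:system} reads
\begin{equation}\label{eq:Du}
 \Delta u=n+(e^F-1)-\sum_{j\geq2}\sigma_j(A).
\end{equation}
Each \(\sigma_j(A)\) is at least quadratic in \(A\), so it expands to order \(N-2+\alpha\). The function \(e^F\) expands to order \(N\). Thus the right side of \eqref{eq:Du} expands to order \(N'-2\), with a constant as its term of degree zero. Solve for each term by Lemma~\ref{lem:linear}(ii), and apply Lemma~\ref{lem:linear}(iii) to what remains. This gives \eqref{eq:expansion} for \(u\) with \(N'\) in place of \(N\). The new terms have degree in \(2+\Gamma\) or are affine.

The second equation in \eqref{eq:system} reads
\[
 \Delta F=-S+\tr\bigl((I-(I+A)^{-1})F''\bigr).
\]
By the Neumann series and what we have just proved, \(I-(I+A)^{-1}\) expands to order \(N'-2\), and it lies in \(O_0(\alpha)\). The matrix \(F''\) lies in \(O_0(0)\) and expands to order \(N-2\). So the right side expands to order \(N'-2\), and Lemma~\ref{lem:linear} applies again.

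Any \(N\notin\Gamma\) is reached in finitely many steps, and each step is quantitative.
\end{proof}

\subsection{Adapted normal coordinates}
We now remove the first terms of \eqref{eq:expansion} by the method of Bochner \cite{Bochner}, keeping every \(D_i\) fixed. For \(k=1\) this is the construction of \cite[\S2.3]{dB}. Related uses of holomorphic automorphisms at cone singularities appear in \cite{HS,CS}. Set
\begin{equation}\label{eq:e}
 e(p)=\min\bigl\{2,\ \beta_i^{-1},\ \beta_i^{-1}+\beta_l^{-1}-2\bigr\},
\end{equation}
where \(i\) and \(l\) run over \(1,\ldots,k\), with \(i\neq l\) in the last entry.

\begin{proposition}[Adapted normal coordinates]\label{prop:normal}
There are adapted coordinates at \(p\) and a potential \(u\) for \(g\) such that
\begin{equation}\label{eq:normal}
 u=\rho^2+O_2\bigl(2+e(p)\bigr).
\end{equation}
If \(k=2\) and \(\beta_1,\beta_2>1/2\), we can moreover arrange that
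\begin{equation}\label{eq:crossing}
 u=\rho^2+2\re(c\,z_1\bar z_2)+O_2(N)
\end{equation}
for some \(c\in\mathbb C\) and some \(N>2+e(p)=\beta_1^{-1}+\beta_2^{-1}\).
\end{proposition}

\begin{proof}
Start in normalized coordinates and subtract \(\ell\). Let \(u_s\) be the first nonzero term in the expansion of \(u-\rho^2\), so that \(s>2\). If there is none with \(s\leq2+e(p)\), we are done.

Otherwise \(s\leq4\). In \eqref{eq:Du} the terms \(\sigma_j(A)\) have degree at least \(2(s-2)\). Hence \(\Delta u_s\) is the part of degree \(s-2\leq2\) of \(e^F-1\). This is a cone polynomial, because the only products of positive degree terms that can contribute are products of two linear functions of \(y,\bar y\). By Lemma~\ref{lem:linear}(i), \(u_s\in\cP_s\). In particular it contains no logarithm, and \eqref{eq:normal} holds if \(s=2+e(p)\).

Suppose that \(s<2+e(p)\). Then \(s<4\) and \(s<2+\beta_i^{-1}\) for all \(i\). So a monomial \eqref{eq:monomial} of degree \(s\), with \(m=\sum m_i\), satisfies one of
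\[
 m=0,\ d=3;\qquad m=1,\ d\leq1;\qquad m=2,\ d=0 .
\]
Apart from holomorphic monomials, and up to conjugation, the possibilities are
\[
 y^ay^b\bar y^c,\qquad y^ar_i^2,\qquad z_i\bar y^a,\qquad z_i\bar z_l\quad(i\neq l).
\]
The last has degree at least \(2+e(p)\) and does not occur. Subtracting a pluriharmonic polynomial, we can therefore write
\[
 u_s=2\re\sum_a\bar y^aV^a+2\sum_ir_i^2\re L_i ,
\]
where \(V^a\) is holomorphic and homogeneous of degree \(s-1\), and \(L_i\) is complex linear in \(y\). In the adapted coordinates
\[
 y'=y+V,\qquad z_i'=z_i\exp(L_i/\beta_i)
\]
we have \(\rho'^2=\rho^2+u_s+O(\rho^{s'})\) for some \(s'>s\). Apply Proposition~\ref{prop:expansion} in the new coordinates. The expansion of \(u-\rho'^2\) starts at a degree greater than \(s\). As \(\Gamma\) is discrete, finitely many steps give \eqref{eq:normal}.

In the case of \eqref{eq:crossing}, the degree \(s=2+e(p)\) still satisfies \(s<4\) and \(s<2+\beta_i^{-1}\). One more step removes everything of that degree except \(z_1\bar z_2\) and its conjugate.
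\end{proof}

\section{Polyhomogeneity}\label{sec:phg}

A neighbourhood of \(p\) is covered by the \(k!\) sectors on which the \(r_i\) are ordered. After relabelling, we work on
\[
 r_1\leq r_2\leq\dots\leq r_k,
\]
with the coordinates \(\theta\), \(y\) and
\begin{equation}\label{eq:x}
 x_1=r_1/r_2,\quad\ldots,\quad x_{k-1}=r_{k-1}/r_k,\quad x_k=r_k .
\end{equation}
These are the usual charts on the manifold with corners obtained by real blow-up of the strata of \(D\), the deepest first. The face \(\{x_j=0\}\) lies over \(D_1\cap\dots\cap D_j\). We denote the semigroup \eqref{eq:Gamma} and the number \eqref{eq:e} of that stratum by \(\Gamma_j\) and \(e_j\).

The notation \(w=\Oc(f)\) means that \(w\), and all its iterated derivatives along
\begin{equation}\label{eq:fields}
 r_i\partial_{r_i},\qquad\partial_{\theta_i},\qquad
 \re\partial_{y^a},\qquad\operatorname{Im}\partial_{y^a},
\end{equation}
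are \(O(f)\). Note that \(x_j\partial_{x_j}=\sum_{i\leq j}r_i\partial_{r_i}\).

\begin{definition}\label{def:phg}
A function \(w=\Oc(1)\) is \emph{polyhomogeneous}, with exponents in closed discrete sets \(E_j\subset[0,\infty)\), if for every \(j\) and \(N\) there is a nonzero polynomial \(P\), with roots in \(E_j\), such that
\[
 P(x_j\partial_{x_j})w=\Oc(x_j^N).
\]
Products of such functions with real powers of the \(x_j\) are also called polyhomogeneous.
\end{definition}

This is Melrose's formulation \cite{Melrose}; see also \cite{Mazzeo}. Integrating the differential equations shows that it is equivalent to the existence, at every face, of an expansion
\begin{equation}\label{eq:phg}
 w\sim\sum_{s\in E_j}\sum_{l=0}^{L_s}a_{s,l}\,x_j^s(\log x_j)^l
\end{equation}
which can be differentiated term by term, and whose coefficients are polyhomogeneous in the other variables. The class is closed under sums, products and the vector fields \eqref{eq:fields}.

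\begin{theorem}[Complete expansion]\label{thm:main}
Let \(g\) be a cscK cone metric, for instance a K\"ahler--Einstein metric as in Remark~\ref{rem:KE}. In any adapted coordinates at \(p\in D\), and on every sector near \(p\), the potential \(u\) is polyhomogeneous, with exponents in \(\Gamma_j\) at \(\{x_j=0\}\). The components of \(g\), of its inverse and of its curvature in the frame of \S2.1 are polyhomogeneous too.
\end{theorem}

The proof has two independent parts. The first bounds all derivatives along \eqref{eq:fields} but gives no decay; compare the tangential regularity in \cite{JMR,YZ}. The second gives expansions but controls no derivatives.

\begin{lemma}[Conormal regularity]\label{lem:conormal}
On a fixed neighbourhood of \(p\), all iterated derivatives of \(u\) and \(F\) along \eqref{eq:fields} lie in \(C^{2,\alpha}\).
\end{lemma}

\begin{proof}
Normalize the coordinates and dilate. We may then assume that \(u''-I\) and \(F''\) are as small as we wish in \(C^\alpha(B_2)\). Consider linear systems
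\begin{equation}\label{eq:linearized}
 \Delta v=G+B_1v''+f_1,\qquad \Delta G=B_2v''+B_3G''+f_2,
\end{equation}
with \(B_1,B_2,B_3\) small in \(C^\alpha\). The estimate \eqref{eq:schauder} and the usual absorption argument bound the interior \(C^{2,\alpha}\) norms of a \(C^{2,\alpha}\) solution by
\[
 C\bigl(\sup|v|+\sup|G|+\|f_1\|_{C^\alpha}+\|f_2\|_{C^\alpha}\bigr).
\]

Let \(Z\) be one of the fields \eqref{eq:fields}. Its flow \(\phi_t\) is holomorphic, preserves \(D\), and multiplies each vector of our frame by a constant. So there is a constant \(a\) such that \((u\circ\phi_t,F\circ\phi_t+at)\) solves \eqref{eq:system}. Subtract \((u,F)\) and divide by \(t\). For small \(t\) the quotients solve a system \eqref{eq:linearized} with \(f_1=f_2=0\). They are uniformly bounded, since \(u\) and \(F\) are Lipschitz and \(Z\) is bounded for \(g_\beta\). Letting \(t\to0\) gives \(Zu,ZF\in C^{2,\alpha}\).

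Now assume the claim for derivatives of order at most \(m\). Differentiate \eqref{eq:system} \(m\) times off \(D\). The derivatives of order \(m\) solve the linearization of \eqref{eq:system}, which has the form \eqref{eq:linearized}. Its coefficients and the functions \(f_1,f_2\) are polynomials in \((u'')^{-1}\) and in the matrices \(w''\), where \(w\) is a derivative of \(u\) or \(F\) of order less than \(m\). By the inductive hypothesis their difference quotients along \(\phi_t\) are bounded in \(C^\alpha\). The same argument therefore gives the claim for order \(m+1\). The balls can be shrunk at each step so that they all contain \(B_1\).
\end{proof}

\begin{lemma}[Uniform expansions]\label{lem:uniform}
Let \(w\) be \(u\) or \(e^{-F}\). For each \(j\) and each \(N>2\) with \(N\notin\Gamma_j\), we have, uniformly on the sector near \(p\),
\begin{equation}\label{eq:uniform}
 w=\sum_{s\in\Gamma_j,\ s<N}\ \sum_{l\leq L}a_{s,l}\,x_j^s(\log x_j)^l+O(x_j^N).
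\end{equation}
The \(a_{s,l}\) are bounded functions independent of \(x_j\), and \(a_{0,l}=0\) for \(l>0\).
\end{lemma}

\begin{proof}
Fix all coordinates except \(x_j\). As \(x_j\to0\) the point tends to some \(q\in D_1\cap\dots\cap D_j\). Put \(d=r_{j+1}\), or \(d=1\) if \(j=k\). There is a uniform \(\kappa>0\) such that, on the \(g_\beta\)-ball of radius \(\kappa d\) about \(q\), the functions \(z_i^{\beta_i}/\beta_i\) with \(i>j\) are holomorphic coordinates. Use them as tangential coordinates, translate \(q\) to the origin, and dilate by \(d^{-1}\). The ball becomes \(B_\kappa\) in the model with \(j\) cone factors. Our point becomes \(\delta_{x_j}(\xi)\), where \(\xi\) does not depend on \(x_j\) and \(1\leq\rho(\xi)\leq\sqrt j\).

The rescaled K\"ahler form \(d^{-2}\omega\) is uniformly equivalent to the model. In particular, as a closed positive current it has bounded mass. On a smaller ball it therefore has a plurisubharmonic potential \(\tilde u\) which is bounded in \(L^1\), and hence in every \(L^m\) with \(m<\infty\). The volume density of the model lies in \(L^{1+\eps}\), so \(\tilde u\) is bounded in \(L^2(g_\beta)\). Since \(\Delta\tilde u\) is bounded, the local sup estimate bounds \(\tilde u\).

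Rescaling does not increase the \(C^\alpha\) norms of \(\Delta u\) and \(\Delta F\), nor the scalar curvature. By \eqref{eq:schauder}, \(\tilde u\) and \(F\) are bounded in \(C^{2,\alpha}\) on a ball of fixed size, uniformly in \(q\). The linear map which normalizes the coordinates at \(q\) is bounded, has bounded inverse, and commutes with dilations. Proposition~\ref{prop:expansion} now gives \eqref{eq:uniform} for \(\tilde u\) and \(e^{-F}\), with uniform constants, when \(x_j\) is small.

Finally, \(u-d^2\tilde u\) is pluriharmonic and uniformly bounded on the rescaled ball. Its Taylor series is an expansion of the form \eqref{eq:uniform}. For \(x_j\) bounded below there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(w\) be \(u\) or \(e^{-F}\). By Lemma~\ref{lem:conormal}, \(w=\Oc(1)\). In the variables \((\log x,\theta,y)\) we use, on cubes of fixed size, the interpolation inequality
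\[
 \|f\|_{C^m}\leq C_m\|f\|_{C^0}^{1/2}\|f\|_{C^{2m}}^{1/2}.
\]
Let \(R\) be the remainder in \eqref{eq:uniform}. Choose a polynomial \(P\), with roots in \(\Gamma_j\), such that \(P(x_j\partial_{x_j})\) annihilates the sum in \eqref{eq:uniform}. We have \(R=O(x_j^N)\), and all derivatives of \(R\) along \(x_j\partial_{x_j}\) are bounded. Interpolating in that one variable gives
\[
 P(x_j\partial_{x_j})w=P(x_j\partial_{x_j})R=O(x_j^{N/2}).
\]
The left side is also \(\Oc(1)\). Interpolating in all variables shows that it is \(\Oc(x_j^{N/4})\). As \(N\) can be arbitrarily large, \(w\) is polyhomogeneous.

Each \(r_i\) is a monomial in the \(x_j\), so the entries of \(u''\) are polyhomogeneous. The inverse of \(u''\) is \(e^{-F}\) times its adjugate. The statement about the curvature follows.
\end{proof}

\section{Curvature and Chern forms}\label{sec:curvature}

In flat coordinates for \(g_\beta\), our sign convention makes the linear part of \(R_{i\bar jk\bar l}\) equal to \(-\partial_i\partial_{\bar j}g_{k\bar l}\).

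\begin{theorem}[Curvature growth]\label{thm:curvature}
Let \(g\) be a cscK cone metric. On every sector near \(p\in D\),
\begin{equation}\label{eq:bound}
 |\Rm(g)|_g\leq C\prod_{j=1}^kx_j^{\,e_j-2}.
\end{equation}
If \(k=2\) and \(\beta_1,\beta_2>1/2\), the product equals \(r_1^{1/\beta_1-2}r_2^{1/\beta_2-2}\). In that case, in the coordinates of \eqref{eq:crossing} and for any \(\kappa>0\),
\begin{equation}\label{eq:pole}
 R_{1\bar21\bar2}=-\frac{(1-\beta_1)(1-\beta_2)\,c}{z_1\bar z_2}+o\bigl(|z_1z_2|^{-1}\bigr)
\end{equation}
as \(\rho\to0\) with \(r_1,r_2\geq\kappa\rho\). So the bound is attained whenever \(c\neq0\).
\end{theorem}

Theorem~\ref{thm:main} lets us check such estimates one face at a time, away from the corners.

\begin{lemma}\label{lem:faces}
\begin{enumerate}
\item[(i)] Let \(w\) be polyhomogeneous. Suppose that, for each \(j\), \(w=O(x_j^{a_j})\) as \(x_j\to0\) with the other coordinates fixed. Then \(w=\Oc(\prod_jx_j^{a_j})\).
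\item[(ii)] Suppose that \(u=\rho^2+O_2(2+a)\) at a point of \(D\), with \(0<a\leq2\). Where all \(r_i\geq\kappa\rho\), we have \(|\nabla^m(g-g_\beta)|\leq C_{m,\kappa}\,\rho^{a-m}\), with \(\nabla\) the connection of \(g_\beta\).
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the coefficients in \eqref{eq:phg} with \(s<a_j\), or with \(s=a_j\) and \(l>0\), vanish identically. Applying \eqref{eq:phg} in one variable after another gives the bound.

For (ii), dilate the region \(\rho\sim\lambda\) to unit size. It then stays away from \(D\). There \(u''-I\) and \(F\) are \(O(\lambda^a)\) in \(C^\alpha\), and the scalar curvature is \(O(\lambda^2)\). Apply the ordinary interior Schauder estimates alternately to the two equations in \eqref{eq:system}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curvature}]
Let \(x_j\to0\) with the other coordinates fixed, and let \(q\) be the limit point. In the adapted normal coordinates at \(q\), the curve stays in a region \(r_1,\ldots,r_j\geq\kappa\rho\), and \(\rho\) is comparable to \(x_j\) along it. By Proposition~\ref{prop:normal} and Lemma~\ref{lem:faces}(ii), the curvature is \(O(x_j^{e_j-2})\) on this curve. Its components are polyhomogeneous, so Lemma~\ref{lem:faces}(i) gives \eqref{eq:bound}.

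For \eqref{eq:pole}, write \(e=e(p)\) and use the flat coordinates \(w_i=z_i^{\beta_i}/\beta_i\). By Lemma~\ref{lem:faces}(ii) and interpolation, the fourth derivatives of the remainder in \eqref{eq:crossing} are \(o(\rho^{e-2})\). The quadratic part of the curvature is \(O(\rho^{2e-2})\). Since \(d^2z_i/dw_i^2=(1-\beta_i)z_i^{1-2\beta_i}\), the component in these coordinates is
\[
 -c\,(1-\beta_1)(1-\beta_2)\,z_1^{1-2\beta_1}\bar z_2^{\,1-2\beta_2}+o(\rho^{e-2}).
\]
Multiplying by \(z_1^{2\beta_1-2}\bar z_2^{\,2\beta_2-2}\) gives \eqref{eq:pole}.
\end{proof}

\begin{corollary}[Integrability]\label{cor:Lq}
Let \(\beta=\max\beta_i\). If \(\beta\leq1/2\), the curvature is locally bounded. Otherwise it lies in \(L^q_{\mathrm{loc}}\) for all \(q<2\beta/(2\beta-1)\), a range which includes \(q=2\).
\end{corollary}

\begin{proof}
In the first case all \(e_j=2\). In the second, \(2-e_j\leq j(2-\beta^{-1})\) for every \(j\). The volume form is comparable to \(\prod_jx_j^{2j-1}dx_j\,d\theta\,dy\), so \eqref{eq:bound} is in \(L^q\) as soon as \(q(2-\beta^{-1})<2\).
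\end{proof}

The curvature need not lie in \(L^n\), but its invariant polynomials behave better. For compact \(X\), define the total Chern class of the pair by
\[
 c(X,\beta)=c\bigl(T_X(-\log D)\bigr)\prod_i\bigl(1+\beta_i[D_i]\bigr).
\]

\begin{theorem}[Chern--Weil formula]\label{thm:chern}
Let \(g\) be a cscK cone metric on a compact manifold \(X\), with K\"ahler form \(\omega\). Every polynomial in \(\omega\) and the Chern forms \(c_j(g)\) is integrable on \(X\). It defines a closed current, whose class is the same polynomial in \([\omega]\) and the \(c_j(X,\beta)\).
\end{theorem}

\begin{proof}
Call a form on \(X\setminus D\) \emph{good} if, locally and for some \(\eps>0\), the form and its differential are combinations with bounded coefficients of products of
\[
 r_i^\eps\,dz_i/z_i,\qquad r_i^\eps\,d\bar z_i/\bar z_i,\qquad dy^a,\qquad d\bar y^a .
\]
Good forms make up a differential algebra, and they are good in the sense of Mumford. Hence they are integrable, and their differential as currents is the pointwise one \cite[Propositions 1.1 and 1.2]{Mumford}. We can write \(\omega=\omega_0+dd^c\varphi\), with \(\omega_0\) smooth and \(\varphi\) locally in \(C^{2,\alpha}\), and then \(d^c\varphi\) is good. It suffices to show that \(c(g)\) is a smooth representative of \(c(X,\beta)\) plus the differential of a good form.

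We work in the holomorphic frame
\[
 z_i^{1-\beta_i}\partial_{z_i},\qquad\partial_{y^a},
\]
defined on angular sectors. The Gram matrix \(h\) of \(g\) and its inverse are polyhomogeneous and \(\Oc(1)\). Let \(Z\) be \(z_i\partial_{z_i}\) or its conjugate. By \eqref{eq:base} and Lemma~\ref{lem:faces}(ii), \(Zh=O(x_j^\alpha)\) at the faces with \(j\geq i\). Since \(\prod_{j\geq i}x_j=r_i\), Lemma~\ref{lem:faces}(i) gives \(Zh=\Oc(r_i^\alpha)\). So the connection matrix \(h^{-1}\partial h\) is good.

Next we construct a comparison connection. The bundle \(V=T_X(-\log D)\) has the local frame \(\tau_i=z_i\partial_{z_i}\), \(\tau_a=\partial_{y^a}\). The restriction of \(\tau_i\) to \(D_i\) does not depend on the coordinates. Extend it to a smooth section \(t_i\) on a small neighbourhood \(U_i\) of \(D_i\). Using a partition of unity, choose a Hermitian metric on \(V\) for which the \(t_i\) are orthonormal, and a unitary connection \(\nabla^0\) for which they are parallel. Let \(P_i\) be the orthogonal projection onto \(t_i\). Give \(\mathcal O(D_i)\) a norm for which the defining section \(s_i\) has length one outside a compact subset of \(U_i\), and put
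\[
 \eta_i=\partial\log|s_i|^2,\qquad \nabla^1=\nabla^0+\sum_i\beta_i\eta_iP_i .
\]
The \(P_i\) are parallel, commute, and annihilate the curvature of \(\nabla^0\). Therefore
\[
 c(\nabla^1)=c(\nabla^0)\prod_i\Bigl(1+\beta_i\,\frac{\sqrt{-1}}{2\pi}\,d\eta_i\Bigr),
\]
which is a smooth representative of \(c(X,\beta)\).

In the frame used for \(h\), the \((m,l)\) entry of the connection matrix of \(\nabla^1\) is \(z_m^{\beta_m}z_l^{-\beta_l}C_{ml}\), where the powers are omitted for tangential indices. Here \(C\) is the matrix of \(\nabla^1\) in the frame \(\tau\), minus the diagonal matrix with entries \(\beta_i\,dz_i/z_i\). In the basis \(dz_i/z_i\), \(d\bar z_i/\bar z_i\), \(dy\), \(d\bar y\), the coefficients of \(C\) are smooth and have two properties.
\begin{itemize}
\item Off-diagonal entries of a normal column \(l\) vanish on \(D_l\), because \(\tau_l-t_l\) does.
\item Coefficients of \(dz_i/z_i\) and \(d\bar z_i/\bar z_i\) vanish on \(D_i\), except possibly off the diagonal in row \(i\), because \(P_i\) projects onto \(\tau_i\) along \(D_i\).
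\end{itemize}
Thus an off-diagonal entry of the connection matrix carries positive powers of \(|z_m|\) and \(|z_l|\) for its normal indices. Every coefficient of \(dz_i/z_i\) or \(d\bar z_i/\bar z_i\) carries a positive power of \(|z_i|\). Since \(z_j\partial_{z_j}\) and its conjugate send smooth functions to functions vanishing on \(D_j\), this matrix is good.

The Chern--Simons form \(T\), with \(dT=c(g)-c(\nabla^1)\), is globally defined on \(X\setminus D\). Locally it is a polynomial in the two connection matrices and their differentials. Hence \(T\) is good.
\end{proof}

\begin{corollary}[Energy formula]\label{cor:energy}
Let \(g\) be K\"ahler--Einstein as in Remark~\ref{rem:KE}, and let \(\Rm^\circ\) be the trace-free part of its curvature. There is a constant \(a_n>0\), depending only on \(n\), such that
\[
 a_n\int_{X\setminus D}|\Rm^\circ|^2\,\omega^n
 =\bigl(2(n+1)\,c_2(X,\beta)-n\,c_1(X,\beta)^2\bigr)\cdot[\omega]^{n-2}.
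\]
In particular, the right side vanishes if and only if \(g\) has constant holomorphic sectional curvature.
\end{corollary}

\begin{proof}
The corresponding identity between forms holds pointwise for any K\"ahler--Einstein metric. Integrate it and apply Theorem~\ref{thm:chern}.
\end{proof}

\subsection{Remarks}

\begin{remark}\label{rem:example}
Every small value of \(c\) occurs in \eqref{eq:crossing}. Take \(n=k=2\) and \(\beta_1,\beta_2>1/2\). Put \(H=2\re(c\,z_1\bar z_2)\), and choose \(N\notin\Gamma\) with \(2+e(p)<N<2+2e(p)\). The proof of Lemma~\ref{lem:linear}(iii) gives a bounded linear map \(\mathcal G:O_0(N-2)\to O_2(N)\), on a fixed ball, which inverts \(\Delta\) near the origin. For small \(c\),
\[
 v\longmapsto-\mathcal G\bigl(\det(H+v)''\bigr)
\]
is a contraction of a small ball in \(O_2(N)\). Its fixed point makes \(\rho^2+H+v\) the potential of a Ricci-flat cone metric near the origin.
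\end{remark}

\begin{remark}
Neither the logarithms nor the blow-up of the corners can be avoided. In Remark~\ref{rem:example} take \(\beta_1=\beta_2=2/3\) and \(c\neq0\). The term of degree four satisfies
\[
 \Delta u_4=\tfrac49|c|^2r_1r_2 .
\]
If \(u_4\) were homogeneous, then \(r_1r_2\) would be orthogonal on the link to the harmonic polynomial \(r_1^4-4r_1^2r_2^2+r_2^4\). With \(t=r_1^2\), their inner product is a positive multiple of
\[
 \int_0^1\sqrt{t(1-t)}\,(6t^2-6t+1)\,dt=-\frac{\pi}{64}.
\]
So \(u_4\) contains \(\log\rho\).

Suppose next that \(u\) had an expansion in the variables \(r_1,r_2\) themselves. The average of \(u_4\) over \(\theta\) would be a finite sum of functions \(r_1^ar_2^{4-a}\), with \(0\leq a\leq4\), times polynomials in \(\log r_1,\log r_2\). Only \(a=1,3\) can contribute to \(r_1r_2\). Their Laplacians contain nonzero terms in \(r_1^{-1}r_2^3\) and \(r_1^3r_2^{-1}\) respectively, which nothing can cancel.
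\end{remark}

\begin{remark}
For \(k=1\) and \(\beta_1>1/2\), the bound \eqref{eq:bound} is that of Song--Wang \cite{SW}. By \cite[Theorem~3.1]{dB} it is attained wherever the second fundamental form is nonzero, and then the range in Corollary~\ref{cor:Lq} cannot be enlarged. We have not tried to find the smallest sets of exponents; for \(k=1\) those of \cite{JMR} are smaller than \(\Gamma\). We make no claim about convergence of the expansions.
\end{remark}

\begin{remark}
For smooth \(D\), Corollary~\ref{cor:energy} is due to Song--Wang \cite{SW}; compare Atiyah--LeBrun \cite{AL} in real dimension four. The Miyaoka--Yau inequality which it implies has been approached by other methods, for instance in \cite{GT}; see also \cite{dBpar} for the relation between these metrics and parabolic bundles. The contribution here is the integral formula at normal crossings and its extension to all Chern forms.
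\end{remark}

\end{document}
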